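\documentclass[a4paper,10pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}

\newcommand{\bA}{\mathbf{A}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\sO}{\mathcal{O}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\Hom}{Hom}

\title{An algebraic Oka principle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a smooth variety $X$ over an infinite field is $\bA^1$-naive whenever some morphism from an affine space to $X$ has a rational section. Thus every motivic homotopy class of maps from a smooth affine scheme to $X$ contains a morphism, which is unique up to polynomial homotopy. The hypothesis holds for every smooth variety with a dense open subset isomorphic to an affine space, or to the complement of a subset of codimension at least two in an affine space.

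The proof rests on a homotopy extension theorem. It also shows that these are exactly the $\bA^1$-connected smooth varieties for which the extension of morphisms from smooth closed subschemes of smooth affine schemes is a purely homotopical problem. As an application, the Koras--Russell cubic is a polynomial retract of $\bA^4$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $k$ be an infinite field. We say that a smooth $k$-variety $X$ has a \emph{polynomial parametrization} if there is a morphism $\bA^m\to X$ admitting a section over a dense open subset of $X$. We prove two theorems about such varieties:
\begin{itemize}
\item motivic homotopy classes of maps from smooth affine schemes to $X$ are computed by morphisms and polynomial homotopies;
\item a morphism to $X$ extends along a closed immersion of smooth affine schemes as soon as its homotopy class does, and this property characterizes them among $\bA^1$-connected smooth varieties.
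\end{itemize}
Neither theorem requires $X$ to be proper, affine, or homogeneous. They are explained in \S\ref{ssec:intro-rep} and \S\ref{ssec:intro-ext}, respectively.

\subsection{Affine representability}\label{ssec:intro-rep}

For smooth schemes $T$ and $X$, there is a comparison map
\begin{equation}\label{eqn:comparison}
\Hom(T,X)/{\sim}\;\longrightarrow\;[T,X]_{\bA^1}.
\end{equation}
The relation on the left is generated by morphisms $T\times\bA^1\to X$, and the right-hand side is computed in the motivic homotopy category \cite{MV}. Obstruction theory applies to the right-hand side, whereas geometric questions concern the left-hand side. Following Asok, Hoyois, and Wendt \cite{AHW2}, one calls $X$ \emph{$\bA^1$-naive} if \eqref{eqn:comparison} and its analogs for higher homotopy groups are bijective for all smooth affine $T$. Not every smooth projective variety has this property \cite{BHS}.

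The $\bA^1$-connected examples in the literature come from algebraic groups. They include isotropic reductive groups, many of their homogeneous spaces, and split quadrics \cite{Morel,AHW2,AsokQuadrics}, and in each case the proof uses the Bass--Quillen property of torsors. To our knowledge, the problem has remained open even for the complement of an arbitrary curve in $\bA^3$, and for the blowup of $\bP^3$ along an arbitrary smooth curve.

Theorem~\ref{thm:naive} states that \emph{every smooth variety with a polynomial parametrization is $\bA^1$-naive}. By Example~\ref{ex:examples}, this covers:
\begin{enumerate}
\item smooth varieties with a dense open subset $\bA^n-Y$, where $Y$ is empty or has codimension at least $2$;
\item smooth hypersurfaces $uv=p(z_1,\dotsc,z_n)$, where $p\neq 0$ has a zero in $k^n$;
\item smooth proper retract rational varieties.
\end{enumerate}

\subsection{Extending morphisms}\label{ssec:intro-ext}

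Say that $X$ has the \emph{interpolation property} if, for every closed immersion $Z\subset T$ of smooth affine schemes, a morphism $Z\to X$ extends to $T$ whenever its class lies in the image of $[T,X]_{\bA^1}\to[Z,X]_{\bA^1}$. Theorem~\ref{thm:characterization} states that the following conditions on a smooth variety $X$ are equivalent:
\begin{itemize}
\item $X$ has a polynomial parametrization;
\item $X$ is $\bA^1$-connected and has the interpolation property.
\end{itemize}

Applying this to identity maps, we find that a smooth affine variety is a retract of an affine space if and only if it is $\bA^1$-contractible and has a polynomial parametrization (Corollary~\ref{cor:retract}). For instance, the Koras--Russell cubic
\[
\{x+x^2y+z^2+t^3=0\}\subset\bA^4_{\bC}
\]
is a retract of $\bA^4_\bC$, and hence admits a polynomial contraction (Corollary~\ref{cor:KR}). Its $\bA^1$-contractibility is a theorem of Dubouloz and Fasel \cite{DF}, whose proof does not produce such a contraction.

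This example answers in the negative, for $n=4$ and $k=\bC$, Costa's question whether every retract of $k[x_1,\dotsc,x_n]$ is a polynomial ring \cite{Costa}. In characteristic zero the answer is positive for $n\leq 3$ \cite{Costa,Nagamine}. Non-polynomial retracts also arise from any failure of Zariski cancellation, such as Gupta's in positive characteristic \cite{Gupta}.

\subsection{Polynomial points}

Call a morphism to $X$ \emph{polynomial} if it factors through an affine space. Such a morphism extends along any closed immersion of affine schemes. The core of the paper is Theorem~\ref{thm:local}: if $X$ is affine and has a polynomial parametrization, and $B$ is a local ring of a smooth variety, then every morphism $\bA^n_B\to X$ is polynomial.

The proof has the same outline as the proof of the geometric case of the Bass--Quillen conjecture, but there is no group acting on $X$. Two constructions replace it. The first moves the initial point of a homotopy while keeping the homotopy fixed on a closed subscheme (Proposition~\ref{prop:transport}). The second factors a monic family of curves in $X$ through an open subset of an affine space (Proposition~\ref{prop:horrocks}). This reduces the theorem to complements of codimension two, which we treat directly.

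From Theorem~\ref{thm:local} we deduce a homotopy extension theorem. Nisnevich excision then follows because a certain fiber product of rings is an increasing union of polynomial rings.

\subsection{Analogies with Oka theory}

Gromov proved that every continuous map from a Stein manifold to an elliptic complex manifold is homotopic to a holomorphic map, and he introduced an algebraic notion of ellipticity \cite{Gromov}. For algebraically elliptic targets, Forstneri\v{c} showed that holomorphic homotopies starting at a morphism can be approximated by polynomial ones \cite{Forstneric}. However, the literal algebraic analogs of the Oka principle and of interpolation fail for smooth projective targets \cite{LT}. Our theorems say that both hold for varieties with a polynomial parametrization, once topological homotopy classes are replaced by motivic ones. The remaining comparison, between motivic and topological classes, is surveyed in \cite{ABH}.

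We do not prove that every algebraically elliptic variety is $\bA^1$-naive, and we do not treat finite fields.

\subsection{Related work}

Affine representability began with Morel's theorem on vector bundles \cite{Morel}. It was extended by Schlichting \cite{Schlichting} and by Asok, Hoyois, and Wendt \cite{AHW1,AHW2}, whose excision criterion we use.

The dilation lemma and the patching argument go back to Quillen \cite{Quillen}, and Gromov used the same dilation to extend locally defined sprays \cite[\S3.5]{Gromov}. The role of monic polynomials is modeled on Horrocks's theorem \cite{Horrocks}. The induction on dimension follows Lindel \cite{Lindel} and Colliot-Th\'el\`ene and Ojanguren \cite{CTO}, and it uses Gabber's presentation lemma \cite{CTHK}. The shears of \S\ref{ssec:codim2} are those of Gromov and Winkelmann \cite{Gromov,Winkelmann}.

Proposition~\ref{prop:charts} is a polynomial version of Banecki's theorem that smooth retract rational varieties are uniformly retract rational \cite{Banecki}. For the algebraic ellipticity of proper varieties of this kind, see \cite{AKZ,Banecki}.

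\subsection{Conventions and notation}

The field $k$ is infinite, and all rings are commutative $k$-algebras. A \emph{variety} is an integral separated $k$-scheme of finite type. A \emph{smooth local ring} is the local ring of a smooth variety at a point, not necessarily closed. Unless stated otherwise, $t$, $u$, and $y$ denote finite tuples of variables.

We write $X(A)$ for the set of morphisms $\Spec A\to X$. The notation $x\equiv x'\bmod I$ means that $x$ and $x'$ have the same image in $X(A/I)$. When $X$ is affine, we fix a closed embedding in an affine space and regard points as tuples of coordinates.

We set $A[\Delta^n]=A[t_0,\dotsc,t_n]/(\sum t_i-1)$ and $\Sing X(A)=X(A[\Delta^\bullet])$. The map $\Sing X(A)\to\Sing X(A[y])$ is always a weak equivalence.

\section{Polynomial points}\label{sec:points}

This section contains the parts of the argument that do not involve moving homotopies. In \S\ref{ssec:descent} we define polynomial points and reduce their study over smooth local rings to the case of fields. In \S\ref{ssec:codim2} we treat complements of codimension two. In \S\ref{ssec:charts} we use these complements to show that a parametrization can be made to pass through any finite set of points.

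\subsection{Dilation and descent}\label{ssec:descent}

\begin{defn}
Let $X$ be a $k$-scheme of finite type. A point $x\in X(A)$ is \emph{polynomial} if $x=\Phi(\mu)$ for some morphism $\Phi\colon\bA^L\to X$ and some $\mu\in\bA^L(A)$.
\end{defn}

Thus a smooth variety has a polynomial parametrization if and only if its generic point is polynomial. We use the following facts freely.
\begin{itemize}
\item If $x$ is polynomial, so is its image under any ring homomorphism. So is $\rho(x,v)$, for any morphism $\rho\colon X\times\bA^m\to X'$ and any $v\in\bA^m(A)$.
\item A polynomial point lifts along every surjection of rings. Conversely, every point with values in a polynomial ring over $k$, on any set of variables, is polynomial.
\item If $x\in X(A)$ becomes polynomial over $S^{-1}A$, it becomes polynomial over $A_f$ for some $f\in S$.
\end{itemize}
In the rest of \S\ref{ssec:descent}, $X$ is an affine $k$-scheme of finite type.

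\begin{lem}[Dilation]\label{lem:dilation}
Let $A$ be a ring and $a\in A$.

\noindent{\em(i)} Let $x\in X(A)$ and $\Phi\in X(A_a[y])$ with $\Phi(0)=x$. For $n\gg0$, the point $\Phi(a^ny)$ is the image of some $\Psi\in X(A[y])$ with $\Psi(0)=x$.

\noindent{\em(ii)} If $\Psi,\Psi'\in X(A[y])$ agree at $y=0$ and over $A_a[y]$, then $\Psi(a^ny)=\Psi'(a^ny)$ for $n\gg0$.
\end{lem}

\begin{proof}
Suppose that a polynomial in $A[y]$ has zero constant term and vanishes in $A_a[y]$. Then it is killed by the substitution $y\mapsto a^ny$ for $n\gg 0$. This proves (ii). For (i), a first such substitution clears the denominators in the coordinates of $\Phi$, giving a tuple over $A[y]$ with constant term $x$. A second substitution makes the finitely many equations of $X$ hold.
\end{proof}

A ring homomorphism $C\to D$ is an \emph{analytic isomorphism along $h\in C$} if it is flat, $h$ is a nonzerodivisor, and $C/h\to D/h$ is bijective. Then $C/h^n\simeq D/h^n$ for all $n$, and therefore
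\begin{equation}\label{eqn:analytic}
C\simeq C_h\times_{D_h}D,\qquad D_h=C_h+h^nD\quad\text{for all }n\geq0.
\end{equation}
In particular, an element of $C_h$ whose image lies in $h^nD$ belongs to $h^nC$. Analytic isomorphisms are preserved by adjoining variables.

\begin{lem}\label{lem:gluing}
Let $C\to D$ be an analytic isomorphism along $h$. Let $\Phi\colon\bA^L\to X$, $\mu\in\bA^L(D_h)$, and $n\geq0$ be such that $\Phi(\mu+h^ny)\in X(D[y])$. Write $\mu=\mu'+h^n\eta$ with $\mu'\in\bA^L(C_h)$ and $\eta\in\bA^L(D)$. Then
\[
x'=\Phi(\mu'+h^ny)
\]
belongs to $X(C[y])$, and $x'(\eta)=\Phi(\mu)$ in $X(D)$.
\end{lem}

\begin{proof}
The point $x'$ is defined over $C_h[y]$. Over $D_h[y]$ it equals $\Phi(\mu+h^n(y-\eta))$, which is defined over $D[y]$. Now apply \eqref{eqn:analytic}.
\end{proof}

We recall Gabber's presentation lemma \cite[Theorem 3.1.1]{CTHK}. Let $T$ be a smooth affine variety of dimension $d\geq1$ over the infinite field $k$, let $S\subset T$ be a finite set of points, and let $Z\subsetneq T$ be a reduced closed subscheme. Then there exist a morphism $\varphi\colon T\to\bA^{d-1}\times\bA^1$ with first component $\psi$, an open subset $W\subset\bA^{d-1}$, and an open subset $U\subset\psi^{-1}(W)$ containing $S$, such that:
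\begin{itemize}
\item $\psi|Z$ is finite, and $Z\cap U=Z\cap\psi^{-1}(W)$;
\item $\varphi|U$ is \'etale and restricts to a closed immersion $Z\cap U\to\bA^1_W$;
\item $U\cap\varphi^{-1}(\varphi(Z\cap U))=Z\cap U$.
\end{itemize}

\begin{prop}\label{prop:gabber}
Let $T$ be a smooth affine variety of dimension $d\geq1$, and let $S\subset T$ be a nonempty finite set of points. Suppose that $x\in X(\sO(T)[t])$ becomes polynomial over $k(T)[t]$. Then the restriction of $x$ to $\Spec\sO_{T,S}[t]$ factors through a morphism $\bA^N_{B'}\to X$, where $B'$ is a semilocal ring of $\bA^{d-1}$. If $S$ is a single point, $B'$ can be chosen local.
\end{prop}

\begin{proof}
Choose $f\neq0$ in $\sO(T)$ such that $x=\Phi(\mu)$ over $\sO(T)_f[t]$. Apply Gabber's lemma to $Z=V(f)_{\mathrm{red}}$, and let $B'$ be the semilocal ring of $\bA^{d-1}$ at $\psi(S)$.

The base change $Z_{B'}$ is finite over $B'$, and $\varphi$ identifies it with a reduced divisor in $\bA^1_{B'}$. Since $C=B'[s]$ is factorial, this divisor is defined by some $h\in C$. Let $D$ be the semilocal ring of $T$ at $S$ and the closed points of $Z_{B'}$. The map $C\to D$ is a localization of an \'etale map, so $D/h$ is reduced. The listed properties therefore give $D/h=\sO(Z_{B'})=C/h$. Hence $C\to D$ is an analytic isomorphism along $h$, and $D_h=D_f$.

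By Lemma~\ref{lem:dilation}, $\Phi(\mu+h^ny)\in X(D[t,y])$ for $n\gg0$. By Lemma~\ref{lem:gluing}, the restriction of $x$ to $D[t]$ is a specialization of a point of $X(B'[s,t,y])$. Finally, $\sO_{T,S}$ is a localization of $D$.
\end{proof}

\begin{cor}\label{cor:fields}
Suppose that every point of $X(K[t_1,\dotsc,t_n])$ is polynomial, for all $n\geq 0$ and all function fields $K$ of smooth varieties. Then every point of $X(B[t_1,\dotsc,t_n])$ is polynomial, for all $n\geq0$ and all smooth local rings $B$.
\end{cor}

\begin{proof}
Write $B=\sO_{T,p}$ and use induction on $\dim T$, for all $n$ at once. The case $\dim T=0$ is part of the hypothesis. Otherwise, shrink $T$ so that it is affine and the given point is defined over $\sO(T)[t]$. Now apply Proposition~\ref{prop:gabber} and the induction hypothesis.
\end{proof}

\subsection{Complements of codimension two}\label{ssec:codim2}

Let $Y\subset\bA^N$ be a closed subset of codimension at least $2$, and let $U=\bA^N-Y$. The results below are trivial if $Y$ is empty, so we assume that it is not.

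Call $v\in k^N$ \emph{admissible} if the leading form of some polynomial vanishing on $Y$ is nonzero at $v$. Every $v$ outside a proper closed subset is admissible. Fix an admissible $v$, and let $s$ be a single variable. For a polynomial curve of the form
\begin{equation}\label{eqn:monic}
\gamma_c(s)=c_0+c_1s+\dotsb+c_{d-1}s^{d-1}+vs^d,\qquad d\geq1,
\end{equation}
with $c_i\in\bA^N(C)$, the ideal of $\gamma_c^{-1}(Y)$ contains a monic polynomial. Hence $\gamma_c^{-1}(Y)$ is finite over $C$.

\begin{lem}\label{lem:monic}
Let $C$ be a ring, and let $f\in U(C[s])$ be of the form \eqref{eqn:monic}. If $f(0)$ is polynomial, then so is $f$.
\end{lem}

\begin{proof}
By finiteness, the set of $c\in\bA^{Nd}$ for which $\gamma_c$ meets $Y$ is closed. Let $P_1,\dotsc,P_r$ generate its ideal. The formula
\[
\rho(c_0;\,c_1,\dotsc,c_{d-1},b,s)=\gamma_c\Bigl(s\sum_jb_jP_j(c)\Bigr)
\]
defines a morphism $\rho\colon U\times\bA^{N(d-1)+r+1}\to U$. Indeed, at a point where the sum is nonzero, the whole curve $\gamma_c$ avoids $Y$, and at a point where it is zero, the value is $c_0$.

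Write $f=\gamma_c$. Since $f$ avoids $Y$, there are $b_j\in C$ with $\sum_jb_jP_j(c)=1$. Then $f=\rho(f(0);c_1,\dotsc,c_{d-1},b,s)$.
\end{proof}

\begin{prop}\label{prop:codim2}
{\em(i)} If $C$ is a semilocal ring, every point of $U(C)$ is polynomial.

\noindent{\em(ii)} If $K$ is a field, every point of $U(K[t_1,\dotsc,t_n])$ is polynomial.
\end{prop}

\begin{proof}
(i) Let $x\in U(C)$. Choose $x_0\in U(k)$ and an admissible $v$. For $w\in k^N$, set
\[
f(s)=x_0+s(x-x_0)+s(s-1)(vs+w).
\]
Over any residue field of $C$, the set of $w$ for which $f$ meets $Y$ has dimension at most $\dim Y+1<N$. Since $k$ is infinite, some $w\in k^N$ avoids these sets for all maximal ideals of $C$. Then $f^{-1}(Y)$ is finite over $C$ with empty closed fibers, so it is empty. By Lemma~\ref{lem:monic}, $f$ is polynomial, and hence so is $x=f(1)$.

(ii) We use induction on $n$, starting from (i). Let $f\in U(K[t_1,\dotsc,t_n])$ with $n\geq1$. Over the field $K(t_1,\dotsc,t_n)$, the lines joining $f$ to points of $Y$ sweep out a set of dimension less than $N$. We can therefore choose an admissible $v\in k^N$ such that the line $f+\bA^1v$ avoids $Y$.

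The set $Y+\bA^1v$ is closed, because the projection along $v$ is finite on $Y$. Hence there is a polynomial $Q$ that vanishes on $Y$, is invariant under translation along $v$, and satisfies $Q(f)\neq0$. The shears
\[
z\longmapsto z+\lambda Q(z)v
\]
define an action of the additive group on $U$.

After a $K$-linear change of variables, we may assume that the leading coefficient of $Q(f)$ with respect to $t_n$ is some $\kappa\in K^\times$. For $M\gg0$, the point
\[
f'=f+\kappa^{-1}t_n^MQ(f)v
\]
of $U$ has the form \eqref{eqn:monic} with $s=t_n$. It is polynomial by Lemma~\ref{lem:monic} and the induction hypothesis. Applying the inverse shear, we conclude that $f$ is polynomial.
\end{proof}

For coprime nonzero polynomials $h,e\in\sO(\bA^N)$, define the affine variety
\[
J(h,e)=\{(z,\alpha,\beta)\in\bA^{N+2}\mid\alpha h(z)+\beta e(z)=1\}.
\]

\begin{cor}\label{cor:J}
Let $C$ be a semilocal ring, or a polynomial ring in finitely many variables over a smooth local ring. Then every $C$-point of $J(h,e)$ is polynomial.
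\end{cor}

\begin{proof}
The projection $J(h,e)\to\bA^N-V(h,e)$ is a torsor under the additive group, and $V(h,e)$ has codimension at least $2$. The pullback of this torsor to an affine space is trivial, so it is again an affine space. Hence a point of $J(h,e)$ is polynomial as soon as its projection is. We conclude by Proposition~\ref{prop:codim2} and Corollary~\ref{cor:fields}.
\end{proof}

\subsection{Charts}\label{ssec:charts}

From here until the end of Section~\ref{sec:lifting}, $X=\Spec R$ is a smooth affine variety with a polynomial parametrization. It has a r\-a\-t\-i\-o\-n\-a\-l point, so it is geometrically integral.

\begin{defn}\label{defn:chart}
A \emph{chart} of $X$ is a triple $(a,\sigma,\pi)$, where $0\neq a\in R$ and
\[
D(a)\xrightarrow{\;\sigma\;}\bA^m\xrightarrow{\;\pi\;}X
\]
is a factorization of the inclusion. An \emph{exponent} of the chart is an integer $\ell\geq1$ such that $a^\ell\sigma$ is regular on $X$ and the formula
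\begin{equation}\label{eqn:spray}
\rho(z,y)=\pi\bigl(\sigma(z)+a(z)^\ell y\bigr)
\end{equation}
extends to a morphism $\rho\colon X\times\bA^m\to X$.
\end{defn}

By hypothesis $X$ has a chart, and by Lemma~\ref{lem:dilation} every chart has an exponent.

\begin{lem}\label{lem:poles}
Let $(a,\sigma,\pi)$ be a chart, $W\subset\bA^N$ a nonempty open subset, and $F\colon W\to X$ a morphism with $a(F)\neq0$. Then $F$ factors through a variety of the form $J(h,e)$.
\end{lem}

\begin{proof}
Let $e$ be the least common denominator of the coordinates of $F$. We may assume that $W=D(e)$. Up to a unit on $D(e)$, the function $a(F)$ is a polynomial $h$ coprime to $e$. Write
\[
\mu=\sigma(F)=G/(eh)^i,
\]
where $G$ has polynomial entries and $i\geq1$. Let $\ell$ be an exponent of the chart. On $J=J(h^{\ell+i},e^i)$, consider
\[
\mu'=\beta e^i\mu=\frac{\beta G}{h^i}=\mu-h^\ell\,\frac{\alpha G}{e^i}.
\]
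The middle expression shows that $\pi(\mu')$ is regular where $h\neq0$. The last expression and \eqref{eqn:spray} show that it is regular where $e\neq0$. These two open subsets cover $J$, so we obtain a morphism $J\to X$. Its composite with the section $D(e)\to J$ given by $\alpha=0$ and $\beta=e^{-i}$ is $F$.
\end{proof}

\begin{prop}\label{prop:charts}
Every finite set of points of $X$ is contained in the open subset $D(a)$ of some chart. Consequently, every point of $X$ with values in a semilocal ring is polynomial.
\end{prop}

\begin{proof}
We may assume that $\dim X\geq1$. Let $S\subset X$ be finite and nonempty. Apply Proposition~\ref{prop:gabber} to the identity of $X$, with no variables $t$. It shows that $\Spec\sO_{X,S}\to X$ factors through a morphism $F\colon W\to X$, where $W$ is open in an affine space.

The morphism $F$ is dominant, so it factors through some $J(h,e)$ by Lemma~\ref{lem:poles}. By Corollary~\ref{cor:J}, the point $\Spec\sO_{X,S}\to X$ is polynomial. Its factorization through an affine space spreads out to a principal open neighborhood of $S$.

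For the last assertion, take $S$ to be the image of the set of closed points.
\end{proof}

\section{Lifting homotopies}\label{sec:lifting}

The main result of this section, Theorem~\ref{thm:local}, says that all homotopies in $X$ over smooth local rings are polynomial. There are three ingredients:
\begin{itemize}
\item In \S\ref{ssec:sprays}, we move the initial point of a homotopy, over an arbitrary ring.
\item In \S\ref{ssec:patching}, we deduce that lifting a homotopy is a Zariski-local problem.
\item In \S\ref{ssec:horrocks}, we treat curves that leave a chart only along a finite subscheme.
\end{itemize}
They are combined in \S\ref{ssec:local}.

\subsection{Sprays}\label{ssec:sprays}

A \emph{spray} on $X$ is a morphism $\rho\colon X\times\bA^m\to X$ with $\rho(z,0)=z$. For example, \eqref{eqn:spray} is a spray. If $\rho$ and $\rho'$ are sprays, then so is $(z,y,y')\mapsto\rho'(\rho(z,y),y')$.

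\begin{lem}\label{lem:congruence}
Let $(a,\sigma,\pi)$ be a chart with exponent $\ell$ and associated spray $\rho$. Let $C$ be a domain, $I\subset C$ an ideal, and $0\neq h\in C$. Suppose that $x,x'\in X(C)$ satisfy
\[
a(x)C=a(x')C=hC\qquad\text{and}\qquad x'\equiv x\bmod h^{3\ell}I.
\]
Then $\sigma(x')-\sigma(x)$ has entries in $h^\ell I$. In particular, $x'=\rho(x,v)$ for some $v$ with entries in $I$.
\end{lem}

\begin{proof}
Write $\sigma=\tau/a^\ell$ with $\tau$ regular on $X$. Then
\[
\sigma(x')-\sigma(x)=\frac{\tau(x')a(x)^\ell-\tau(x)a(x')^\ell}{a(x)^\ell a(x')^\ell}.
\]
The numerator has entries in $h^{3\ell}I$, and the denominator is a unit times $h^{2\ell}$.
\end{proof}

\begin{lem}\label{lem:diagonal}
Let $A$ be a ring, $I\subset A$ an ideal, and $x,x'\in X(A)$ with $x'\equiv x\bmod I$. Then there exist $P\in1+I$, a spray $\rho$, and a tuple $v$ with entries in $IA_P$, such that $x'=\rho(x,v)$ in $X(A_P)$.
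\end{lem}

\begin{proof}
The universal case is $A=R\otimes_kR$ with the ideal of the diagonal, so it suffices to treat domains. By Proposition~\ref{prop:charts}, the image of $\Spec A/I$ in $X$ is covered by the open subsets $D(a_1),\dotsc,D(a_r)$ of finitely many charts. We use induction on $r$.

If $r=0$, we take $P=0$. Otherwise, we may localize at $1+I$ and assume that $I$ is contained in the Jacobson radical of $A$. Put $h=a_r(x')$. The elements $a_i(x')$ generate the unit ideal, so we can write $1=e+ch$ with $e\in(a_1(x'),\dotsc,a_{r-1}(x'))$.

Apply the induction hypothesis to $A_e$. We obtain an element $\alpha\in A$ congruent modulo $I$ to a power of $e$, a spray $\rho$, and a tuple $v$ with entries in $IA_\alpha$, such that $x'=\rho(x,v)$ over $A_\alpha$. The elements $\alpha$ and $h$ are comaximal, since they are comaximal modulo $I$.

Let $\ell$ be an exponent of the $r$th chart. Choose $n\geq 1$ such that $\alpha^nv$ has entries in $I$, and choose $\lambda\in\alpha^nA$ with $1-\lambda\in h^{3\ell}A$. Set
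\[
x''=\rho(x,\lambda v)\in X(A),
\]
where $\lambda v$ is understood to be $0$ if $\alpha=0$. We claim that $x''\equiv x'\bmod h^{3\ell}I$. Over $A_\alpha$, this holds because $v-\lambda v$ has entries in $h^{3\ell}IA_\alpha$. Over $A_h$, it holds because $x''\equiv x\equiv x'\bmod I$. This proves the claim.

If $h=0$, then $x''=x'$ and we are done. Otherwise, $a_r(x'')\in h(1+I)$ generates $hA$. By Lemma~\ref{lem:congruence}, we have $x'=\rho'(x'',v')$ for a spray $\rho'$ and some $v'$ with entries in $I$. The composite of the two sprays has the required property.
\end{proof}

\begin{prop}\label{prop:transport}
Let $A$ be a ring and $I\subset A$ an ideal. Let $w\in X(A[u])$ and $g\in X(A)$ with $g\equiv w(0)\bmod I$. Then there exists $F\in X(A[u])$ such that
\[
F(0)=g\qquad\text{and}\qquad F\equiv w\bmod IA[u].
\]
\end{prop}

\begin{proof}
By Lemma~\ref{lem:diagonal}, we have $g=\rho(w(0),v)$ over $A_P$, where $P\in1+I$ and $v$ has entries in $IA_P$. The point $\rho(w(u),v)\in X(A_P[u])$ equals $g$ at $u=0$. By Lemma~\ref{lem:dilation}, for $n\gg0$ the point $\rho(w(P^nu),v)$ comes from some $F\in X(A[u])$ with $F(0)=g$. In the ring $A/I=A_P/IA_P$, we have $P=1$ and $v=0$. Hence $F\equiv w$.
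\end{proof}

\subsection{Patching}\label{ssec:patching}

\begin{prop}\label{prop:patching}
Let $B$ be a ring, and suppose that $x\in X(B[t])$ becomes polynomial over $B_{\mathfrak p}[t]$ for every prime $\mathfrak p\subset B$.

\noindent{\em(i)} Let $A\to B$ be a surjection, and let $x_0\in X(A)$ be a lift of $x(0)$. Then $x$ lifts to a point $\tilde x\in X(A[t])$ with $\tilde x(0)=x_0$.

\noindent{\em(ii)} If $x(0)$ is polynomial, then so is $x$.
\end{prop}

\begin{proof}
(i) Let $u$ be a tuple of the same length as $t$. Let $\mathfrak q$ be the set of $b\in A$ for which there exists a morphism $F\colon X\times\Spec A[t,u]\to X$ satisfying
\[
F(z;t,0)=z\qquad\text{and}\qquad F(x(t);t,u)=x(t+bu)\ \text{ in }X(B[t,u]).
\]
It suffices to prove that $1\in\mathfrak q$, for then we can take $\tilde x(t)=F(x_0;0,t)$.

The set $\mathfrak q$ is an ideal. Indeed, suppose that $F$ and $F'$ are witnesses for $b$ and $b'$. Then $F(z;t,cu)$ is a witness for $cb$, and $F'(F(z;t,u);t+bu,u)$ is a witness for $b+b'$. Moreover, $\mathfrak q$ contains the kernel of $A\to B$. It is therefore enough to prove the following: if $b\in A$ and $x$ is polynomial over $B_b[t]$, then a power of $b$ lies in $\mathfrak q$.

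For such a $b$, the point $x$ lifts to some $w\in X(A_b[t])$. Consider the surjection
\[
(R\otimes_kA_b)[t]\longrightarrow B_b[t]
\]
defined on $R$ by $x(t)$. Modulo its kernel, the tautological point $z\in X(R)$ is congruent to $w(t)$. Apply Proposition~\ref{prop:transport} to the homotopy $w(t+u)$ and the point $z$. We obtain $F\in X((R\otimes_kA_b)[t,u])$ such that
\[
F(z;t,0)=z\qquad\text{and}\qquad F(x(t);t,u)=x(t+u)\ \text{ in }X(B_b[t,u]).
\]
By the two parts of Lemma~\ref{lem:dilation}, for $n\gg0$ the point $F(z;t,b^nu)$ comes from a witness for $b^n$.

(ii) Apply (i) with $A$ a polynomial ring over $k$.
\end{proof}

\subsection{Monic curves}\label{ssec:horrocks}

In this subsection, $s$ and $t$ are single variables.

\begin{prop}\label{prop:horrocks}
Let $(a,\sigma,\pi)$ be a chart, $B$ a smooth local ring, and $x\in X(B[s])$. Suppose that $h=a(x)$ is a unit times a monic polynomial. Then $x$ is polynomial.
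\end{prop}

We first approximate $x$ near $V(h)$ by a polynomial point. The approximation leaves the chart at additional, unwanted values of $s$. We send these values to infinity by a change of parameter.

\begin{proof}
If $h$ is a unit, then $x=\pi(\sigma(x))$. We may thus assume that $\deg h\geq1$. Let $\ell$ be an exponent of the chart and put $n=3\ell$. Write $B=A/I$, where $(A,\mathfrak m)$ is a local ring of an affine space over $k$. A bar will denote reduction modulo $I$.

\emph{Step 1: an approximate lift.}
The ring $B[s]/h^n$ is semilocal. By Proposition~\ref{prop:charts}, there exists $x_1\in X(A[s])$ with $\bar x_1\equiv x\bmod h^n$. Put $q=a(x_1)$. Then
\[
\bar q=h\bar e\qquad\text{with}\qquad\bar e\in1+h^{n-1}B[s].
\]
Choose a lift $e\in A[s]$ of $\bar e$.

\emph{Step 2: a new parameter.}
Modulo $\mathfrak m$, the polynomials $h$ and $e$ are nonzero and coprime. Hence we can find a monic $p\in A[s]$ such that
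\[
\deg p>\deg e,\qquad\bar p\equiv s\bar e\bmod h^n,\qquad p\equiv1\bmod(\mathfrak m,e).
\]
To do so, take $\bar p=s\bar e+h^nr$, where $r$ has large degree and a suitable leading coefficient, and is inverse to $h^n$ modulo $(\mathfrak m,e)$. By Nakayama's lemma, $(p,e)=A[s]$. The substitution $t\mapsto p/e$ therefore induces an isomorphism
\[
A[t][s]/(p-te)\simeq A[s]_e.
\]
In particular, $A[s]_e$ is finite and free over $A[t]$. Set
\[
E=(1+IA[t])^{-1}A[t],\qquad E_1=E\otimes_{A[t]}A[s]_e.
\]
Then $E_1$ is a domain, finite and free over $E$, and $I$ is contained in the Jacobson radicals of both rings. We have $\bar E=B[t]$ and $\bar E_1=B[s]_{\bar e}$, and
\begin{equation}\label{eqn:t=s}
t\equiv s\bmod h^n\bar E_1.
\end{equation}

\emph{Step 3: an analytic isomorphism.}
We have $\bar E_1/\bar q=B[s]/h$. By \eqref{eqn:t=s}, the map $B[t]\to\bar E_1/\bar q$ is surjective, with kernel generated by $h(t)$. By Nakayama's lemma, $E\to E_1/q$ is surjective. Its kernel is a projective ideal, because $E_1/q$ has projective dimension at most $1$ over $E$. As $E$ is factorial, this kernel is generated by a single element $g$, and $\bar gB[t]=h(t)B[t]$.

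Since $n\geq2$, the congruence \eqref{eqn:t=s} gives $dt/ds\equiv1\bmod(I,q)$. Thus $E\to E_1$ is \'etale at the closed points of $V(q)$, and hence along all of $V(q)$. Now $\Spec E_1/q$ is a section of the morphism $\Spec E_1/g\to\Spec E/g$, and this morphism is \'etale along the section. So the section is open and closed. Consequently, there is a localization $D$ of $E_1$ such that
\[
gD=qD,\qquad D/g\simeq E_1/q\simeq E/g.
\]
In other words, $E\to D$ is an analytic isomorphism along $g$. Its reduction $B[t]\to\bar D$ is an analytic isomorphism along $\bar g$. The ring $\bar D$ is a nonzero localization of $B[s]$, in which $\bar g$, $\bar q$, $h(s)$, and $h(t)$ all generate the same ideal.

\emph{Step 4: descent.}
Let $\mu=\sigma(x_1)\in\bA^m(D_g)$. Since $gD=a(x_1)D$, formula \eqref{eqn:spray} shows that $\pi(\mu+g^\ell y)\in X(D[y])$. Choose $\mu'\in\bA^m(E_g)$ with $\mu'\equiv\mu\bmod g^\ell D$. By Lemma~\ref{lem:gluing},
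\[
x'=\pi(\mu'+g^\ell y)\in X(E[y]).
\]
We claim that $x(t)\in X(B[t])$ is a specialization of $x'$. By \eqref{eqn:t=s}, we have
\[
\bar x_1\equiv x(s)\equiv x(t)\bmod\bar g^{\,n}\bar D.
\]
Lemma~\ref{lem:congruence}, applied with the unit ideal, shows that $\sigma(x(t))-\bar\mu$ has entries in $\bar g^{\,\ell}\bar D$. The same is then true of $\sigma(x(t))-\bar\mu'$. The latter has entries in $B[t]_{\bar g}$, so by \eqref{eqn:analytic} it equals $\bar g^{\,\ell}\eta$ for some $\eta\in\bA^m(B[t])$. Hence $x(t)=\bar x'(\eta)$ over $B[t]_{\bar g}$, and therefore over $B[t]$. This proves the claim.

The ring $E[y]$ is a localization of a polynomial ring over $k$. Thus $x$ factors through a morphism $F\colon W\to X$, where $W$ is open in an affine space. We have $a(F)\neq0$ because $a(x)\neq0$. By Lemma~\ref{lem:poles} and Corollary~\ref{cor:J}, the point $x$ is polynomial.
\end{proof}

\subsection{Homotopies over smooth local rings}\label{ssec:local}

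\begin{thm}\label{thm:local}
Let $X$ be a smooth affine variety with a polynomial parametrization, and let $B$ be a smooth local ring. Then every point of $X(B[t_1,\dotsc,t_n])$ is polynomial.
\end{thm}

\begin{proof}
By Corollary~\ref{cor:fields}, we may assume that $B=K$ is the function field of a smooth variety. We use induction on $n$, the case $n=0$ being Proposition~\ref{prop:charts}.

Let $x\in X(K[t_1,\dotsc,t_n])$ with $n\geq1$. Choose a chart $(a,\sigma,\pi)$ containing the image of the generic point, so that $a(x)\neq0$. After a $K$-linear change of variables, $a(x)$ is a unit times a monic polynomial in $t_n$.

The local rings of $C=K[t_1,\dotsc,t_{n-1}]$ are smooth local rings. By Proposition~\ref{prop:horrocks}, the point $x$ is polynomial over $C_{\mathfrak p}[t_n]$ for every prime $\mathfrak p\subset C$. Its restriction to $t_n=0$ is polynomial by the induction hypothesis. We conclude by Proposition~\ref{prop:patching}(ii).
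\end{proof}

\section{The Oka principle}\label{sec:oka}

We now allow $X$ to be non-affine and prove the results stated in the introduction. The homotopy extension theorem is proved in \S\ref{ssec:extension}, and affine representability is deduced from it in \S\ref{ssec:naive}. In \S\ref{ssec:interpolation}, we characterize the varieties to which these theorems apply and give examples.

\subsection{Homotopy extension}\label{ssec:extension}

\begin{lem}\label{lem:jouanolou}
Let $X$ be a smooth variety with a polynomial parametrization. Then there exist a smooth affine variety $\tilde X$ with a polynomial parametrization and a morphism $\tilde X\to X$ such that $\Sing\tilde X(A)\to\Sing X(A)$ is a trivial Kan fibration for every ring $A$.
\end{lem}

\begin{proof}
By the Jouanolou--Thomason lemma \cite[Proposition 4.4]{Weibel}, there is a torsor $\tilde X\to X$ under a vector bundle such that $\tilde X$ is affine. Its pullback to an affine scheme is a vector bundle. In particular, its pullback to an affine space is a retract of an affine space. It follows that the generic point of $\tilde X$ is polynomial.

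Similarly, the lifts of a given $n$-simplex of $\Sing X(A)$ are the elements of a projective $A[\Delta^n]$-module. Compatible sections of such a module over the faces of $\Delta^n$ extend to $\Delta^n$, since this holds for polynomials.
\end{proof}

\begin{thm}\label{thm:fibration}
Let $X$ be a smooth variety with a polynomial parametrization. Let $A\to B$ be a surjection of rings, with $B$ smooth over $k$. Then
\[
\Sing X(A)\longrightarrow\Sing X(B)
\]
is a Kan fibration. In particular, taking $B=0$, the simplicial set $\Sing X(A)$ is a Kan complex for every ring $A$.
\end{thm}

\begin{proof}
By Lemma~\ref{lem:jouanolou}, every lifting problem for $X$ comes from one for $\tilde X$. We may thus assume that $X$ is affine.

Choose coordinates $t=(t_1,\dotsc,t_n)$ on $\Delta^n$ in which the given horn is the union of the coordinate hyperplanes. We are given compatible points $f_i\in X(A[t]/t_i)$ and a point $x\in X(B[t])$ extending their images. The $f_i$ have a common value at the origin, which lifts $x(0)$. By Theorem~\ref{thm:local} and Proposition~\ref{prop:patching}(i), the point $x$ has a lift $w\in X(A[t])$.

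We correct $w$ on one face at a time. Suppose that $w$ lifts $x$ and restricts to $f_i$ for all $i<j$. Let $A'$ and $B'$ be the polynomial rings over $A$ and $B$ in the variables $t_i$ with $i\neq j$, and let
\[
I=\ker(A'\to B')\cap(t_1)\cap\dotsb\cap(t_{j-1})\subset A'.
\]
Then $f_j\equiv w|_{t_j=0}\bmod I$. By Proposition~\ref{prop:transport}, there is $F\in X(A'[t_j])$ with $F|_{t_j=0}=f_j$ and $F\equiv w\bmod IA'[t_j]$. Thus $F$ lifts $x$ and restricts to $f_i$ for all $i\leq j$.
\end{proof}

\subsection{Affine representability}\label{ssec:naive}

A smooth scheme $X$ is \emph{$\bA^1$-naive} if, for every smooth $k$-algebra $A$, the canonical map from $\Sing X(A)$ to the motivic mapping space from $\Spec A$ to $X$ is a weak equivalence. By \cite[Proposition 2.1.3]{AHW2}, this holds if and only if $\Sing X$ satisfies \emph{affine Nisnevich excision}. The latter means that the square
\begin{equation}\label{eqn:excision}
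\begin{array}{ccc}
\Sing X(A)&\longrightarrow&\Sing X(B)\\[2pt]
\big\downarrow&&\big\downarrow\\[2pt]
\Sing X(A_a)&\longrightarrow&\Sing X(B_a)
\end{array}
\end{equation}
is homotopy Cartesian whenever $A$ is smooth, $a\in A$, and $A\to B$ is an \'etale map with $A/a\simeq B/a$.

\begin{lem}\label{lem:union}
In this situation, suppose that $A$ is a domain and $a\neq0$. Let $A_a[y]\to B_a$ be a homomorphism of $A_a$-algebras. Then
\[
C=A_a[y]\times_{B_a}B
\]
is an increasing union of polynomial rings over $A$.
\end{lem}

\begin{proof}
The map $A\to B$ is an analytic isomorphism along $a$. If $v$ denotes the image of $y$, then $C=\{f\in A_a[y]\mid f(v)\in B\}$. By \eqref{eqn:analytic}, we can choose tuples $v_n$ over $A_a$ with $v_n\equiv v\bmod a^nB$. Put
\[
y_n=(y-v_n)/a^n.
\]
Then $A[y_n]$ is a polynomial ring over $A$, and it is contained in $C$. We have $y_n=ay_{n+1}+(v_{n+1}-v_n)/a^n$, and the last term has entries in $A$ by \eqref{eqn:analytic}. Hence $A[y_n]\subset A[y_{n+1}]$.

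Let $f\in C$, and write $f(v_n+y)=\sum_\alpha f_\alpha(v_n)y^\alpha$, where the $f_\alpha\in A_a[y]$ do not depend on $n$. Then
\[
f=f(v_n)+\sum_{\alpha\neq0}a^{n|\alpha|}f_\alpha(v_n)\,y_n^\alpha.
\]
The images of the $f_\alpha(v_n)$ in $B_a$ have denominators bounded independently of $n$. So for $n\gg0$, the coefficients with $\alpha\neq0$ map into $B$. Evaluating at $v$, we see that $f(v_n)$ also maps into $B$. By \eqref{eqn:analytic}, all the coefficients lie in $A$, so that $f\in A[y_n]$.
\end{proof}

\begin{thm}\label{thm:naive}
Every smooth variety with a polynomial parametrization is $\bA^1$-naive.
\end{thm}

\begin{proof}
By Lemma~\ref{lem:jouanolou}, we may assume that $X$ is affine. To prove that \eqref{eqn:excision} is homotopy Cartesian, we may treat each component of $\Spec A$ separately. The case $a=0$ is trivial, so we assume that $A$ is a domain and $a\neq0$.

Choose a surjection of $A_a$-algebras $A_a[y]\to B_a$. The bottom map of \eqref{eqn:excision} factors as
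\[
\Sing X(A_a)\longrightarrow\Sing X(A_a[y])\longrightarrow\Sing X(B_a).
\]
The first map is a weak equivalence, and the second is a Kan fibration by Theorem~\ref{thm:fibration}. The homotopy pullback in \eqref{eqn:excision} is therefore
\[
\Sing X(A_a[y])\times_{\Sing X(B_a)}\Sing X(B)=\Sing X(C),
\]
with $C$ as in Lemma~\ref{lem:union}. By that lemma, $\Sing X(A)\to\Sing X(C)$ is a filtered colimit of weak equivalences, hence a weak equivalence.
\end{proof}

\begin{cor}\label{cor:classes}
Let $X$ be a smooth variety with a polynomial parametrization, and let $T$ be a smooth affine scheme.

\noindent{\em(i)} Every class in $[T,X]_{\bA^1}$ contains a morphism. Two morphisms in the same class are joined by a single morphism $T\times\bA^1\to X$.

\noindent{\em(ii)} Let $Z\subset T$ be a smooth closed subscheme and $f\colon Z\to X$ a morphism. Every class in $[T,X]_{\bA^1}$ that restricts to the class of $f$ contains an extension of $f$.
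\end{cor}

\begin{proof}
Part (i) follows from Theorem~\ref{thm:naive}, because $\Sing X(\sO(T))$ is a Kan complex. For (ii), use (i) to choose a morphism $g$ in the given class and a polynomial homotopy from $g|Z$ to $f$. By Theorem~\ref{thm:fibration}, this homotopy extends to a homotopy on $T$ starting at $g$. Its endpoint extends $f$.
\end{proof}

\subsection{Interpolation and retracts of affine space}\label{ssec:interpolation}

Recall that $X$ is \emph{$\bA^1$-connected} if the Nisnevich sheaf $\pi_0^{\bA^1}(X)$ associated with $T\mapsto[T,X]_{\bA^1}$ is a point. The interpolation property was defined in \S\ref{ssec:intro-ext}.

\begin{thm}\label{thm:characterization}
A smooth variety has a polynomial parametrization if and only if it is $\bA^1$-connected and has the interpolation property.
\end{thm}

\begin{proof}
Suppose that $X$ has a polynomial parametrization. It has the interpolation property by Corollary~\ref{cor:classes}(ii). To see that it is $\bA^1$-connected, we may assume that it is affine, by Lemma~\ref{lem:jouanolou}.

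By Proposition~\ref{prop:charts}, every point of $X$ with values in a local ring lies in some chart $(a,\sigma,\pi)$, and is therefore homotopic to $\pi(0)$. Any two charts have a rational point in common, since $X(k)$ is dense in $X$. So all the points $\pi(0)$ are homotopic to one another, and all stalks of $\pi_0^{\bA^1}(X)$ are trivial.

Conversely, suppose that $X$ is $\bA^1$-connected and has the interpolation property. The map of sheaves $X\to\pi_0^{\bA^1}(X)$ is an epimorphism \cite[\S2, Corollary 3.22]{MV}, so $X$ has a rational point $x_0$. The stalk of $\pi_0^{\bA^1}(X)$ at the generic point of $X$ is trivial. Hence there is a nonempty affine open subset $V\subset X$ whose inclusion has the same class as the constant map $x_0$.

Choose a closed immersion $V\subset\bA^m$. Constant maps extend to $\bA^m$. By the interpolation property, so does the inclusion $V\to X$.
\end{proof}

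\begin{ex}\label{ex:examples}
The following smooth varieties have polynomial parametrizations.
\begin{enumerate}
\item Any $X$ with a dense open subset $\bA^n-Y$, where $Y$ is empty or has codimension at least $2$. This follows from Proposition~\ref{prop:codim2}(i), applied to the generic point. Blowups of $\bA^n$ and $\bP^n$ along smooth centers are of this form.
\item Any smooth hypersurface $uv=p(z_1,\dotsc,z_n)$, where $p\neq0$ vanishes at some $z_0\in k^n$. The morphism
\[
(u,w)\longmapsto\bigl(u,\;p(z_0+uw)/u,\;z_0+uw\bigr)
\]
from $\bA^{1+n}$ is an isomorphism over $u\neq0$.
\item Any proper $X$ that is retract rational, meaning that some dense open subset of $X$ is a retract of an open subset of some $\bA^n$. By properness, the retraction extends to a morphism $\bA^n-Y\to X$ with $Y$ of codimension at least $2$. We conclude again by Proposition~\ref{prop:codim2}(i).
\end{enumerate}
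\end{ex}

\begin{cor}\label{cor:retract}
For a smooth closed subvariety $X\subset\bA^n$, the following conditions are equivalent:
\begin{enumerate}
\item there is a morphism $\bA^n\to X$ that restricts to the identity of $X$;
\item $X$ is $\bA^1$-contractible and has a polynomial parametrization.
\end{enumerate}
\end{cor}

\begin{proof}
Clearly (1) implies (2). If (2) holds, then $[X,X]_{\bA^1}$ is a point. By Corollary~\ref{cor:classes}(ii), the identity of $X$ extends to $\bA^n$.
\end{proof}

\begin{cor}\label{cor:KR}
The Koras--Russell cubic $X=\{x+x^2y+z^2+t^3=0\}$ is a retract of $\bA^4_\bC$. In particular, there is a morphism $X\times\bA^1\to X$ joining the identity to a constant map, and $\bC[x,y,z,t]$ has a retract that is not a polynomial ring.
\end{cor}

\begin{proof}
The variety $X$ is smooth. It is $\bA^1$-contractible by \cite{DF}, which builds on \cite{HKO}, and it is not isomorphic to $\bA^3$ by \cite{ML}. Substitute
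\[
z=1-\tfrac12x+x^2u,\qquad t=-1+x^2v.
\]
Then $x+z^2+t^3$ is divisible by $x^2$ in $\bC[x,u,v]$. Setting $y=-(x+z^2+t^3)/x^2$ defines a morphism $\bA^3\to X$, which is an isomorphism over $x\neq0$. By Corollary~\ref{cor:retract}, there is a retraction $r\colon\bA^4\to X$. The morphism $(p,\lambda)\mapsto r(\lambda p)$ is the required contraction.
\end{proof}

\end{document}
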